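\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Smooth Free Actions on Products of Three Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\sub}{\subset}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
The rank problem asks whether a finite group of rank $r$ acts freely on a product of $r$ spheres. We show that every group of odd order and rank three acts freely and smoothly on a product of three spheres. In rank three, the earlier general result covered only $p$-groups, and produced finite complexes instead of manifolds. The main step converts towers of equivariant spherical fibrations, of any length at least two, into smooth actions. It also shows that $PSL_2(p^r)$, for $p$ odd and $r\ge 3$, acts freely and smoothly on a product of $r$ spheres.
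\end{abstract}

\section{Introduction}

There are two ways to ask which finite groups act freely on a product of spheres. We may look for an action on a {\em finite complex} with the homotopy type of the product, or for a {\em smooth} action on the product itself. Both questions are measured by the rank of the group $G$, which is the largest $r$ such that $(\Z/p)^r\sub G$ for some prime $p$. Benson and Carlson \cite{bc} conjectured that $r$ spheres are enough for finite complexes. In rank one this is a theorem of Swan \cite{sw}. For manifolds, Milnor \cite{mi} found an extra condition in rank one, and Madsen, Thomas and Wall \cite{mtw} showed that it is the only one.

In higher rank, complexes are much easier to find than manifolds. The usual method piles up equivariant spherical fibrations, each lowering the rank of the isotropy groups. The obstructions to building such a fibration have finite order and are killed by fibre joins. The obstructions to building a vector bundle need not have finite order. Thus finite complexes were obtained for large classes of rank two groups by Adem and Smith \cite{as} and Jackson \cite{ja}, and for rank three $p$-groups with $p$ odd by Klaus \cite{kl}. Smooth actions were obtained for rank two $p$-groups by Adem, Davis and \"Unl\"u \cite{adu} and \"Unl\"u and Yal\c c\i n \cite{uy1}. To our knowledge, the smooth problem has remained open for rank three $p$-groups, and even the finite complex problem has remained open for rank three groups of odd order.

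\begin{thm}\label{th1}
Every finite group of odd order and rank three acts freely and smoothly on a product of three standard spheres.
\end{thm}

Two spheres are not enough, by Heller \cite{he}.

The theorem comes from a criterion that holds in every rank. Fix a prime $p$. We consider rational valued functions $\beta$ on the $p$-elements of $G$, such that $\beta(1)=1$ and $\beta(g)$ depends only on the conjugacy class of the subgroup $\langle g\rangle$. A {\em $p$-chain of length $k$} is a sequence $\beta_1,\dots,\beta_k$ of such functions, with families of subgroups ${\mc F}_0\supset\dots\supset{\mc F}_k$, such that
\begin{enumerate}
\item ${\mc F}_0$ consists of all $p$-subgroups, and ${\mc F}_k=\{1\}$;
\item a positive multiple of $\beta_i$ restricts to a character of each $H\in{\mc F}_{i-1}$;
\item ${\mc F}_i$ consists of those $H\in {\mc F}_{i-1}$ for which this character contains the trivial character.
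\end{enumerate}
A chain can always be lengthened, by appending the function that vanishes on all $g\ne1$.

\begin{thm}\label{th2}
Let $k\ge2$. Suppose a finite group $G$ has a $p$-chain of length $k$ for each odd prime $p$, and a $2$-chain of length $k-1$. Then $G$ acts freely and smoothly on a product of $k$ standard spheres, and acts trivially on its homology.
\end{thm}

\begin{thm}\label{th3}
Suppose $G$ has rank $r\ge3$ and its Sylow subgroups of odd order are abelian. Suppose its Sylow $2$-subgroup is dihedral, or is abelian of rank less than $r$. Then $G$ acts freely and smoothly on a product of $r$ standard spheres. In particular, this holds for $PSL_2(p^r)$ with $p$ odd.
\end{thm}

Our setting resembles that of Cappell, Weinberger and Yan \cite{cwy}. They consider surgery problems with free action that carry a reference map to a space with non-free action. By the $\pi$-$\pi$ theorem, the obstruction does not see the singular part of the reference space, which may therefore be changed by equivariant maps that ignore isotropy. The top floor $X\to B$ of a tower of spheres gives a problem of this kind. If the action on $B$ were free, the mapping cylinder would kill the obstruction. We show that, for each subgroup that matters, $B$ may be traded for a free complex. Since $B$ is not a manifold, the theorem of \cite{cwy} does not apply, and we make the trade on the level of chain complexes.

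\section{Towers of Spheres}

In this section and the next, $G$ satisfies the hypothesis of Theorem \ref{th2}, and $P$ is a Sylow $2$-subgroup. We write $Y_{hG}$ for the Borel construction of a $G$-space $Y$, and regard the chain complex $C(Y)$ as an object in the derived category of $\Z G$-modules.

Lengthen the $2$-chain to length $k$. The $i$-th functions of all the chains assemble into one class function $\beta_i$ on $G$, vanishing on the elements whose order is not a prime power. A positive multiple of $\beta_i$ is a virtual character of $G$. We now let ${\mc F}_i$ denote the union of the $i$-th families over all primes.

We use two known results.
\begin{itemize}
\item There is a finite dimensional contractible $G$-CW complex $B_0$ whose isotropy groups have prime power order \cite[Theorem 2.1]{hy}.
\item Let $Y$ be a finite dimensional $G$-CW complex. Let $V_H$ be complex representations of the groups $H$ in a family containing its isotropy groups, compatible under inclusion and conjugation. Then for some $l$ there is a $G$-fibration over $Y$ whose fibre at each $y$ is $G_y$-homotopy equivalent to the sphere $S(V_{G_y}^{\oplus l})$. The total space is $G$-homotopy equivalent to a finite dimensional $G$-CW complex. See \cite{kl} and \cite[Propositions 4.3 and 4.4]{uy2}.
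\end{itemize}
Applying the second result to multiples of $\beta_1,\dots,\beta_k$ in turn gives a tower of $G$-fibrations
\[
X=B_k\stackrel{\xi_k}{\longrightarrow}B=B_{k-1}\longrightarrow\cdots\longrightarrow B_1\stackrel{\xi_1}{\longrightarrow}B_0 .
\]
The fibre of $\xi_i$ is a sphere $S^{n_i}$, and the isotropy groups of $B_i$ lie in ${\mc F}_i$. Therefore $G$ acts freely on $X$, and $P$ acts freely on $B$. Let $N=n_1+\dots+n_k$.

A subgroup $H=A\rtimes Q$ of $G$ is {\em $2$-hyperelementary} if $A$ is cyclic of odd order and $Q$ is a $2$-group. For such $H$, fix a faithful linear character $\chi$ of $A$. Let $U_i$ be the multiple of $\Ind_A^H\chi$ of real dimension $n_i+1$, assuming that $2|G|$ divides $n_i+1$. Then $A$ acts freely on $S(U_i)$.

\begin{prop}\label{p4}
The tower may be chosen to have the following properties.
\begin{enumerate}
\item $4|G|$ divides $n_i+1$, and $n_i\ge n_1+\dots+n_{i-1}+3$.
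\item Each $\xi_i$ is stably $G$-equivalent to a virtual complex representation of $G$.
\item $X/G$ and $B/P$ are homotopy equivalent to finite complexes.
\item The fibration $X/P\to B/P$ is fibre homotopy trivial.
\item For each $2$-hyperelementary $H=A\rtimes Q$ and each prime $p$ dividing $|A|$, there is an index $j=j(p)$ such that the Euler class
\[
e(\xi_i)\in H^{n_i+1}((B_{i-1})_{hH};\Z_{(p)})
\]
is zero for $i\ne j$, and is the pullback of $e(U_j)$ for $i=j$.
\end{enumerate}
\end{prop}

The second property replaces the vector bundles that we do not have. It implies that the fibrations $(B_i)_{hG}\to(B_{i-1})_{hG}$ are oriented, so that the Euler classes are defined.

\begin{proof}
We build the floors one at a time. Before going to the next floor, we replace $\xi_i$ by its $l$-fold fibre join for a sufficiently divisible $l$. This multiplies $n_i+1$ by $l$. Each property persists under further joins, so we may arrange them separately. The first is clear.

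For the second, we may assume that the fibre characters of $\xi_i$ are the restrictions of a virtual representation $V^+-V^-$ of $G$. Let $S^{\xi_i}$ be the fibrewise unreduced suspension. Then $S^{\xi_i}\wedge S^{V^-}$ and $B_{i-1}\times S^{V^+}$ have equivalent fibres, so they are stably $G$-equivalent over the $0$-skeleton. Suppose we have a stable equivalence over the $(d-1)$-skeleton. Both fibrations are trivial over a cell $G/K\times D^d$. Hence the obstruction to extending over this cell lies in $\pi_{d-1}$ of the space of stable $K$-equivariant self equivalences of the sphere. For $d=1$, this is the unit group of the Burnside ring of $K$. For $d>1$, it is the equivariant stable stem $\pi_{d-1}^K$. All these groups are finite, the latter by the tom Dieck splitting \cite{td}, and the smash product induces their group law. Therefore one smash power of the equivalence extends over all the $d$-cells. The process ends because $B_{i-1}$ is finite dimensional.

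For the third, suppose $K$ acts freely on $B_i$. Since $B_i$ is finite dimensional and simply connected, with finitely generated homology, $B_i/K$ is finitely dominated. Up to a shift, $C(B_i)$ is the cone of the cap product with $e(\xi_i)$ on $C(B_{i-1})$. The cone of $e(\xi_i)^l$ is built from $l$ even shifts of the cone of $e(\xi_i)$. Thus the join multiplies the finiteness obstruction by $l$, in the finite group $\tilde K_0(\Z K)$.

For the fourth, the oriented stable spherical fibrations over $B/P$ form a finite group. So a join of $\xi_k$ is stably trivial over $B/P$, and is trivial once $n_k$ is large.

For the fifth, let $p^a$ be the $p$-part of $|A|$. Then $H^*(H;\Z_{(p)})=\Z_{(p)}[y]/(p^ay)$ with $y$ of even degree, and $e(\Ind_A^H\chi)$ is a generator in its degree. Suppose $e(\xi_1),\dots,e(\xi_{i-1})$ all vanish. By the Gysin sequences, the cohomology of $(B_{i-1})_{hH}$ is generated over $H^*(H;\Z_{(p)})$ by classes of odd degree. Therefore $e(\xi_i)=b+c$, where $b$ comes from $H$ and $c$ is nilpotent. Their degree exceeds $n_1+\dots+n_{i-1}$, so $b$ and $c$ are killed by $p^a$. For sufficiently divisible $l$, the binomial theorem gives $e(\xi_i)^l=b^l$. If $b$ is not a generator, then $b^l=0$. If $b$ is a generator, then $b^l$ is the Euler class of the new $U_i$, because two generators of the same degree have the same $l$-th power.

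Suppose instead that an earlier Euler class is $e(U_j)$. Then the $p$-local cohomology of $(B_{i-1})_{hH}$ vanishes above degree $n_1+\dots+n_{i-1}$, so $e(\xi_i)=0$. Finally, the Euler classes cannot all vanish, since $X_{hH}\simeq X/H$ is finite dimensional.
\end{proof}

Forget the action for a moment. The stable equivalences in the second property become stable trivializations of the $\xi_i$. By the first property, they come from actual fibre homotopy trivializations. These give a homotopy equivalence
\[
X\simeq S^{n_1}\times\dots\times S^{n_k}.
\]
The homology has a basis $x_I$, indexed by the subsets $I\sub\{1,\dots,k\}$. The $x_I$ have distinct degrees, and $G$ acts trivially on them because the fibrations are oriented. Let $D$ be the mapping cylinder of $X\to B$. Then $X/G$ is a finite Poincar\'e complex, and $(D/P,X/P)$ is a finite Poincar\'e pair in which both spaces have fundamental group $P$.

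\begin{prop}\label{p5}
There is a smooth degree one normal map $M\to X/G$, whose pullback to $X/P$ bounds a normal map to $(D/P,X/P)$. The universal cover of the latter has the normal invariant of the identity map of $S^{n_1}\times\dots\times S^{n_{k-1}}\times D^{n_k+1}$.
\end{prop}

\begin{proof}
We work with spectra with $G$-action, up to equivariant maps that are non-equivariant equivalences. Thus $B_0$ may be treated as a point. Let $\tau_i=\sum_{j\le i}(\xi_j-1)$. Over $B_{i-1}$ we have the fibrewise cofibre sequence
\[
(B_i)_+\to S^0\to S^{\xi_i}\to\Sigma(B_i)_+ .
\]
Twisting the last map by $-\tau_{i-1}-\xi_i$ gives an equivariant map of Thom spectra $B_{i-1}^{-\tau_{i-1}}\to B_i^{-\tau_i}$, which is an isomorphism on the top homology. By composition, we get equivariant maps $c_i\colon S^0\to B_i^{-\tau_i}$ of degree one. By Proposition \ref{p4}(2), we may regard $\tau_i$ as a virtual vector bundle.

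If $K$ acts freely on $B_i$ with homotopy finite quotient, then $B_i^{-\tau_i}$ is a finite free $K$-spectrum. The norm map from its homotopy orbits to its homotopy fixed points is then an equivalence. Therefore $c_i$ is the transfer of a unique class in $\pi_0((B_i/K)^{-\tau_i})$. This class has degree one, and is compatible with passing to subgroups. For $i=k$ and $K=G$, transversality gives the normal map $M\to X/G$.

The relative Thom spectrum of $-\tau_{k-1}-\xi_k$ over $(D,X)$ is $B^{-\tau_{k-1}}$, and the boundary of $c_{k-1}$ is $c_k$ by construction. Taking $i=k-1$ and $K=P$ gives the normal map to the pair. Under the trivializations chosen above, $c_{k-1}$ is non-equivariantly the collapse map of the standard framed product. This proves the last statement.
\end{proof}

\section{Surgery over a Non-free Space}

Let $\sigma\in L^h_N(\Z G)$ be the surgery obstruction of $M\to X/G$. By Proposition \ref{p5}, its restriction to $P$ is zero. For other subgroups, $D$ is not free and does not give a null cobordism.

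To compare free problems over different spaces, we use the visible $L$-theory of Weiss \cite{we}; see also \cite[\S9 and \S15]{ra}. We take the version defined by all finite free chain complexes, and need the following facts for a finite group $H$.
\begin{enumerate}
\item The $N$-dimensional visible structures on a finite free $\Z H$-complex $C$ form a finitely generated abelian group $VQ^N(C)$. It is a quadratic functor of $C$ and commutes with localization. We write $f_\%$ for the map induced by a chain map $f$. After inverting $2$, a visible structure is just a self dual homotopy class $\varphi\colon C^{N-*}\to C$, and $f_\%\varphi=f\varphi f^*$.
\item A finite oriented Poincar\'e complex $Y$ over $BH$ has a visible structure, obtained by applying the diagonal to the fundamental class. Its cobordism class $\sigma^v(Y)\in VL^N(\Z H)$ is a Poincar\'e bordism invariant. The obstruction of a normal map $M\to Y$ is sent to $\sigma^v(M)-\sigma^v(Y)$ by the symmetrization $1+T$.
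\item There is an exact sequence, natural for group homomorphisms,
\[
\cdots\to L^h_N(\Z H)\stackrel{1+T}{\longrightarrow}VL^N(\Z H)\to H_N(BH;\widehat{\mathbb L})\to L^h_{N-1}(\Z H)\to\cdots .
\]
The homotopy groups of the spectrum $\widehat{\mathbb L}$ are $\Z/8,\Z/2,0,\Z/2$, repeated with period four.
\end{enumerate}

\begin{prop}\label{p6}
If $H=A\rtimes Q$ is a $2$-hyperelementary subgroup with $A\ne1$, then $\sigma^v(X/H)=0$ in $VL^N(\Z H)$.
\end{prop}

The proof first constructs a substitute $X'\to B'$ for $X\to B$, in which the base is also free. Then it shows that $X$ and $X'$ are algebraically cobordant.

\begin{proof}
For $J\sub\{1,\dots,k\}$, let $T_J$ be the product of $k$ spheres whose $i$-th factor is $S(U_i)$ for $i\in J$, and is $S^{n_i}$ with the trivial action for $i\notin J$. Let $T$ be the product of the first $k-1$ factors of $T_{\{1\}}$.

\medskip\noindent{\em The substitute.} The rational cohomology generators of $B$ and $T$ extend over the Borel constructions. They identify both rationalizations with $\prod_{i<k}K(\Q,n_i)$, carrying the trivial action. Define the $H$-space $B'$ by taking the homotopy pullback of
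\[
B_{(2)}\longrightarrow\prod_{i<k}K(\Q,n_i)\longleftarrow T[\tfrac12]
\]
fibrewise over $BH$. Then $B'$ is simply connected and has the cohomology ring of $B$. It is equivalent to $B$ at the prime $2$, and to $T$ at the odd primes. Since $Q$ acts freely on $B$ and $A$ acts freely on $T$, the complex $C(B')$ is perfect at every prime. Therefore $B'_{hH}$ is a finitely dominated Poincar\'e complex.

Let $m=n_k$, and let $X'=B'\times S^m$ with the trivial action on $S^m$. Since $m+1=4s$, the sphere $S^m$ bounds an oriented manifold $W$ of Euler characteristic zero. For example, we may remove a disk from the connected sum of ${\mathbb C}P^{2s}$ and $s$ copies of $S^1\times S^m$. By the product formula for the finiteness obstruction, $B'_{hH}\times(W,S^m)$ is a finite Poincar\'e pair. Therefore
\begin{equation}\label{e1}
\sigma^v(X'_{hH})=0 .
\end{equation}

\medskip\noindent{\em The local comparison.} Let $\varphi$ and $\varphi'$ be the visible structures on $C(X)$ and $C(X')$. The homology groups of $X$, $X'$ and $T_J$ all have the basis $x_I$ and the same intersection form. We call a chain equivalence {\em standard} if it preserves this basis.

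The map $B_{hQ}\to B_{hH}$ is a $\Z_{(2)}$-homology equivalence, because $A$ has odd order and acts trivially on $H_*(B)$. By Proposition \ref{p4}(4), the oriented fibration $X_{hH}\to B_{hH}$ therefore becomes trivial when its fibre is localized at $2$. Thus $X$ and $X'$ are $2$-locally equivalent as $H$-spaces, and we get a standard isometry $C(X')_{(2)}\to C(X)_{(2)}$.

At an odd prime, any standard equivalence can be corrected to a standard isometry. Indeed, two structures inducing the same form on homology differ by a self adjoint automorphism $1+a$, with $a$ zero on homology. Since the complexes are bounded, $a$ is nilpotent. The binomial series then gives a self adjoint square root of $1+a$, which is the identity on homology.

If $p$ is odd and does not divide $|A|$, then the $p$-local complexes are determined by their homology. If $p$ divides $|A|$, then the Gysin triangles and Proposition \ref{p4}(5) give a standard equivalence $C(X)_{(p)}\simeq C(T_{\{j\}})_{(p)}$, where $j=j(p)$. We also have $C(X')_{(p)}\simeq C(T_{\{1\}})_{(p)}$ by construction.

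We say $p$ is {\em bad} if it divides $|A|$ and $j(p)>1$, and {\em good} otherwise. We have shown that there is a standard isometry $C(X')_{(p)}\to C(X)_{(p)}$ at every good prime. At a bad prime, $e(U_j)$ vanishes $p$-locally on $S(U_1)_{hH}$ because $n_j>n_1$. Hence $C(T_{\{1\}})_{(p)}\simeq C(T_{\{1,j\}})_{(p)}$. So we have standard isometries
\begin{equation}\label{e2}
C(X')_{(p)}\simeq C(S(U_1))_{(p)}\otimes E,\qquad
C(X)_{(p)}\simeq C(S^{n_1})_{(p)}\otimes E,
\end{equation}
where $E$ is the chain complex of the product of the last $k-1$ factors of $T_{\{j\}}$, and the right sides carry the product structures.

\medskip\noindent{\em The cobordism.} We will find an integer $u$ and $\Z H$-chain maps $f\colon C(X')\to C(X)$ and $g\colon C(X)\to C(X)$, such that
\begin{equation}\label{e3}
f_\%\varphi'=g_\%\varphi,\qquad
(f_*x_I,\;g_*x_I)=\begin{cases}(ux_I,\;x_I),&1\in I,\\ (x_I,\;ux_I),&1\notin I.\end{cases}
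\end{equation}
The groups of homotopy classes of chain maps are finitely generated, and are rationally detected on homology. Therefore a family of $p$-local maps, one for each prime and all with the same effect on homology, comes from a global map. The equality in $VQ^N(C(X))$ may also be checked one prime at a time. So it suffices to solve \eqref{e3} at each prime, with the same $u$.

Let $p$ be bad, and suppose $u$ is divisible by the $p$-part of $|H|$. We have $C(S^{n_1})=\Z\oplus\Z[n_1]$. By the transfer, there is a $p$-local map $C(S(U_1))\to\Z[n_1]$ of degree $u$. Together with the augmentation, it gives a map $f_1\colon C(S(U_1))_{(p)}\to C(S^{n_1})_{(p)}$. Let $g_1$ be the self map of $C(S^{n_1})_{(p)}$ that is $u$ on $\Z$ and the identity on $\Z[n_1]$. On homology, both $f_1$ and $g_1$ carry the duality map to $u$ times the duality map of $S^{n_1}$. Since $H^{n_1}(H;\Z_{(p)})=0$, a self map of $C(S^{n_1})_{(p)}$ is determined by its effect on homology. Hence the two resulting duality maps are equal. Tensoring with the identity of $E$ and using \eqref{e2} solves \eqref{e3} at $p$.

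For the good primes, consider the projection of $H_*(X)$ onto the span of the $x_I$ with $1\in I$. It is induced by a chain map rationally, and also at each bad prime by \eqref{e2}. So there is a chain map $\pi\colon C(X)\to C(X)$ inducing $q$ times the projection, where $q$ is a product of good primes. Let $u=1+\lambda q$. At a good prime, let $f$ be the standard isometry followed by $1+\lambda\pi$, and let $g=1+\lambda(q-\pi)$. These have the required effect on homology. Since $VQ^N$ is a quadratic functor, there are $v,w\in VQ^N(C(X))$ such that, for all integers $\lambda$,
\[
(1+\lambda\pi)_\%\varphi-(1+\lambda(q-\pi))_\%\varphi=\lambda v+\tbinom{\lambda}{2}w .
\]
The intersection form pairs $x_I$ with the complementary class. Thus both terms on the left are rationally $u\varphi$, and $v,w$ are torsion. The right side therefore vanishes at all good primes once $\lambda$ is divisible by a suitable product of good primes. By the Chinese remainder theorem, we can choose such a $\lambda$ for which $u=1+\lambda q$ is divisible by the $p$-part of $|H|$ for every bad $p$. This solves \eqref{e3}.

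By \eqref{e3}, the map $(f,g)\colon C(X')\oplus C(X)\to C(X)$ kills $\varphi'\oplus-\varphi$, and so underlies a visible pair. The pair is Poincar\'e if the sequence
\[
0\to H^{N-*}(X)\to H_*(X')\oplus H_*(X)\to H_*(X)\to0,
\]
given by $(f,g)$ and its adjoint, is exact. In the degree of $x_I$, the two maps are $(1,-u)$ and $(u,1)$ if $1\in I$, and are $(u,-1)$ and $(1,u)$ if $1\notin I$. So the sequence is exact. All the complexes are finite free up to homotopy. Therefore $\sigma^v(X/H)=\sigma^v(X'_{hH})$, which is zero by \eqref{e1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The group $L^h_N(\Z G)$ is finitely generated and has no odd torsion \cite{wa2}. By Dress \cite{dr}, its localization at $2$ is detected by restriction to the $2$-hyperelementary subgroups. So we localize at $2$ and show that the restriction $\sigma_H$ vanishes for each $H=A\rtimes Q$. We already know this for $2$-groups, and may assume $A\ne1$.

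The inclusion $Q\to H$ has a retraction, and induces an isomorphism on $H_*(-;\widehat{\mathbb L})$. By the exact sequence above, $1+T$ induces an isomorphism
\[
L^h_N(\Z H)/\Ind L^h_N(\Z Q)\cong VL^N(\Z H)/\Ind VL^N(\Z Q).
\]
By Proposition \ref{p6}, $(1+T)\sigma_H$ is the visible signature of a closed manifold over $BH$. This is induced from $Q$, because oriented bordism of $BQ$ maps onto that of $BH$ at the prime $2$. Therefore $\sigma_H$ is induced from $Q$.

The $2$-local Burnside ring of $H$ has an idempotent $\epsilon$ that restricts to $1$ on $Q$, and is a combination of orbits $H/K$ with $K\sub Q$. Since $\sigma_H$ is induced from $Q$, Frobenius reciprocity gives $\sigma_H=\epsilon\sigma_H$. The right side is a combination of the elements $\Ind_K^H\Res_K\sigma$, which are zero. Hence $\sigma=0$, and we may assume $M\to X/G$ is a homotopy equivalence.

It remains to make the universal cover $\tilde M$ diffeomorphic to the standard product. By the $\pi$-$\pi$ theorem \cite{wa1}, the normal map to $(D/P,X/P)$ is normally cobordant to a homotopy equivalence. By Proposition \ref{p5} and the $\pi$-$\pi$ theorem again, the universal cover of its boundary is the standard product. This boundary is normally cobordant to $\tilde M/P$, with some obstruction $z\in L^h_{N+1}(\Z P)$. Thus $\tilde M$ is normally cobordant to the standard product, and the obstruction is the transfer $\bar z\in L_{N+1}(\Z)$ of $z$.

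The image of the transfer $L^h_{N+1}(\Z G)\to L_{N+1}(\Z)$ contains the odd multiple $[G:P]\bar z$, which comes from $\Ind z$. It also contains $2^aL_{N+1}(\Z)$ for some $a$. This is obvious unless $4$ divides $N+1$, and then it holds because the multisignature identifies $L^h_{N+1}(\Z G)[\frac12]$ with $RO(G)[\frac12]$ \cite{wa1,wa2}. Therefore the image contains $\bar z$. By Wall realization, we may change $M$ so that the normal cobordism from $\tilde M$ to the standard product has zero obstruction. The $h$-cobordism theorem completes the proof.
\end{proof}

\section{Chains for Groups of Rank Three}

Most of our chains come from a simple recipe. Give each subgroup of order $p$ a non-negative rational {\em weight} $w$, constant on conjugacy classes. Let $\beta(1)=1$, let $\beta(g)=-w(\langle g\rangle)/(p-1)$ for $g$ of order $p$, and let $\beta$ vanish on the other $p$-elements. For a $p$-group $H$, let $w(H)$ be the total weight of its subgroups of order $p$. Then
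\[
|H|\,\langle\beta,\psi\rangle_H\ge\psi(1)(1-w(H))
\]
for every irreducible character $\psi$, with equality for the trivial one. So a positive multiple of $\beta$ is a character of $H$ if $w(H)\le1$, and $H$ survives to the next family exactly when $w(H)<1$. In particular, a family of groups of rank at most one is reduced to $\{1\}$ by giving every subgroup of order $p$ the weight $1$.

Suppose $Z$ is a central elementary abelian subgroup of rank $s$ in a Sylow $p$-subgroup. At step $i$, for $1\le i\le s$, give each subgroup of order $p$ in $Z$ the weight
\begin{equation}\label{e4}
\frac{p-1}{p^{s-i+1}-1},
\end{equation}
and give the others weight zero. Provided these weights are constant on $G$-conjugacy classes, the survivors of step $i$ are the subgroups $H$ for which $H\cap Z$ has rank at most $s-i$.

\begin{proof}[Proof of Theorem \ref{th3}]
For an abelian Sylow $p$-subgroup, let $Z$ consist of all its elements of order dividing $p$. Then \eqref{e4} gives a $p$-chain whose length is the $p$-rank.

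For a dihedral Sylow $2$-subgroup, let $\beta_1$ be $-\frac13$ on involutions and $\frac13$ on $2$-elements of order at least four (compare \cite{ja}). Up to a multiple, this is the sum of the Galois conjugates of the three dimensional rotation character. The survivors are cyclic, so there is a $2$-chain of length $2\le r-1$. Now apply Theorem \ref{th2}.

The Sylow subgroups of $PSL_2(p^r)$ are dihedral at $2$, elementary abelian of rank $r$ at $p$, and cyclic at the other primes.
\end{proof}

For Theorem \ref{th1}, we need to control conjugacy among the $p$-elements. Let $O_{p'}(G)$ and $O_p(G)$ be the largest normal $p'$-subgroup and $p$-subgroup of $G$.

\begin{prop}\label{p7}
Suppose $G$ has odd order and $p$-rank at most three, and $O_{p'}(G)=1$. Then either the Sylow $p$-subgroup is normal, or $p=3$ and
\[
G=R\rtimes(\Z/13\rtimes\Z/3),\qquad R=(\Z/3^e)^3 .
\]
In the second case, $\Z/13$ acts irreducibly on the subgroup of $R$ of exponent $3$, and $R$ is free of rank one over the group ring $(\Z/3^e)[\Z/3]$.
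\end{prop}

\begin{proof}
By the Feit--Thompson theorem, $G$ is solvable. So $R=O_p(G)$ contains its centralizer. By \cite[Theorem 5.3.13]{go}, $R$ has a characteristic subgroup $K$ of exponent $p$ and class at most two, on which every nontrivial $p'$-automorphism of $R$ acts nontrivially. Refine $1\sub Z(K)\sub K$ to a series of chief factors of $G$. The common centralizer of these factors is then a normal $p$-subgroup containing $R$, and so equals $R$.

The factors have dimension at most four. Indeed, if $Z(K)$ has rank three, then $K=Z(K)$. If it has rank two, then each nonzero vector of $K/Z(K)$ commutes only with its own multiples, so $K/Z(K)$ has dimension at most three. If it has rank one, then $K/Z(K)$ is a symplectic space with no isotropic subspace of dimension three.

Suppose $R$ is not a Sylow subgroup. Then $G$ acts on some factor $W$ through an irreducible group $L$ whose order is divisible by $p$. We have $O_p(L)=1$. Since $L$ has odd order, the Hall--Higman theorem \cite[Theorem 11.1.1]{go} says that an element of order $p$ has minimal polynomial of degree $p$ on $W$. Hence $p=3$, and $W$ has dimension three or four.

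We have $|GL_4(3)|=2^9\cdot3^6\cdot5\cdot13$. So the Fitting subgroup of $L$ has order dividing $65$. An element of order $3$ acts nontrivially on it, so $L$ has a normal subgroup of order $13$. The nontrivial irreducible ${\mathbb F}_3[\Z/13]$-modules have dimension three. Therefore $W$ has dimension three, and $L$ is $\Z/13\rtimes\Z/3$, the odd part of the normalizer of $\Z/13$ in $GL_3(3)$.

Let $x\in G$ be a $13$-element acting nontrivially on $W$. Its eigenvalues are $\zeta,\zeta^3,\zeta^9$ for a primitive $13$-th root of unity $\zeta$. No product of two of these, equal or not, is $1$ or is again one of the three.

If $W$ were a factor of $K/Z(K)$, then $Z(K)$ would have rank at most two and be fixed by $x$. As an $\langle x\rangle$-module, $K/Z(K)$ would be the sum of $W$ and a trivial module. By the eigenvalues, $W$ would pair trivially with all of $K/Z(K)$ under the commutator, which is absurd. So $W=Z(K)=K$ and $G/R=L$. Being minimal normal, $W$ is central in $R$. Since it has rank three, it contains all elements of order $3$ in $R$.

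For odd $p$, if all elements of order $p$ in a $p$-group are central, then the same holds in the quotient by the subgroup they form \cite[III.12]{hu}. Let $W_2/W$ consist of the elements of order dividing $3$ in $R/W$. Then $W_2$ has class at most two and its commutators lie in $W$. So cubing embeds $W_2/W$ equivariantly in $W$. By induction, all $\langle x\rangle$-composition factors of $R$ are isomorphic to $W$. The eigenvalues now force the commutator map from $R/[R,R]\otimes R/[R,R]$ onto $[R,R]/[[R,R],R]$ to vanish. Thus $R$ is abelian, and is $(\Z/3^e)^3$ because $W$ is irreducible.

Since $x$ fixes no nontrivial element of $R$, the Frattini argument shows that the normalizer of $\langle x\rangle$ is a complement to $R$. Finally, $R/3R\cong W$ is free of rank one over ${\mathbb F}_3[\Z/3]$, so $R$ is free of rank one over $(\Z/3^e)[\Z/3]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
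There is no condition at the prime $2$. By Theorem \ref{th2}, it suffices to find a $p$-chain of length at most three for each odd $p$. A chain for $G/O_{p'}(G)$ pulls back to a chain for $G$, so we may assume $O_{p'}(G)=1$. Let $S$ be a Sylow $p$-subgroup. We will use the fact that a non-cyclic $p$-group with a cyclic subgroup of index $p$ has exactly $p+1$ subgroups of order $p$ \cite[\S5.4]{go}.

Suppose $S$ is normal. Let $Z$ consist of its central elements of order dividing $p$, and let $s$ be the rank of $Z$. After the $s$ steps \eqref{e4}, the survivors are the subgroups meeting $Z$ trivially. They have rank at most $3-s$. If $s=3$, we are done. If $s=2$, or if $s=1$ and $S$ has rank at most two, then one more step finishes the chain.

In the remaining case, $s=1$ and $S$ has rank three. We use the class function of Klaus \cite{kl}. Since $p$ is odd, $S$ has a normal subgroup $E\cong(\Z/p)^2$. It contains $Z$, and its centralizer $S_0$ has index $p$ in $S$. Give weight $1$ to the subgroups of order $p$ in $E$ other than $Z$, weight $1/p$ to those not in $S_0$, and weight zero to the rest. Let $H\cap Z=1$.
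\begin{itemize}
\item If $H\cap E\ne1$, then $H$ centralizes $H\cap E$ and $Z$. So $H\sub S_0$ and $w(H)=1$.
\item If $H\cap E=1$, then $(H\cap S_0)\times E$ has rank at most three, so $H\cap S_0$ is cyclic. If $H$ is cyclic, then $w(H)\le1/p$. Otherwise $H$ has $p+1$ subgroups of order $p$, exactly one of which lies in $S_0$, and $w(H)=1$.
\end{itemize}
Thus $w(H)\le1$, with equality for all non-cyclic $H$. The family of subgroups meeting $Z$ trivially is $G$-invariant, so this remains true after averaging the weights over $G$. The averaged weights give the second step. Its survivors are cyclic, and a third step finishes the chain.

Now suppose $G$ is the exceptional group of Proposition \ref{p7}. Write $S=R\rtimes\langle t\rangle$, and let $W\cong(\Z/3)^3$ be the subgroup of $R$ of exponent $3$. Let $\mu$ be a linear character of $S$ that is faithful on $R/[R,t]\cong\Z/3^e$ and has $\mu(t)\ne1$. Let $\beta_1$ be the normalized sum of the Galois conjugates of $\Ind_S^G\mu$.

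On $R$, the representation $\Ind_S^G\mu$ is a sum of $13$ characters. Their kernels meet $W$ in its $13$ planes, and only the plane belonging to $\mu$ is $t$-invariant. On $S$, the representation is the sum of $\mu$ and four representations induced from the other characters of $R$. We claim that a subgroup $H\sub S$ with a nonzero fixed vector has at most four subgroups of order $3$.
\begin{itemize}
\item If $H\sub R$, then $H\cap W$ lies in a plane.
\item Suppose $H\sub\ker\mu$. The elements of order $3$ outside $R$ lie in $t^{\pm1}[R,t]$, and so are not in $\ker\mu$. Thus the elements of order $3$ in $H$ again lie in a plane.
\item Otherwise, $H\not\sub R$ and $H$ fixes a nonzero vector in one of the four induced representations. Then $H\cap W$ is $t$-invariant and lies in a plane that is not $t$-invariant. So $H\cap W$ has order at most $3$, and $H\cap R$ is cyclic of index $3$ in $H$.
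\end{itemize}
This proves the claim. For the second step, give every subgroup of order $3$ the weight $1/4$. A non-cyclic $3$-group has at least four such subgroups, so the survivors are cyclic. A third step finishes the chain.
\end{proof}

\section{Comments}

The general plan, of building a Poincar\'e complex, finding a normal invariant, and testing the obstruction on hyperelementary subgroups, goes back to \cite{mtw}. The towers are due to \cite{as,kl,uy2,hy}. The space $B'$ is an instance of Zabrodsky mixing. Mixing was combined with surgery in the propagation of group actions by Cappell and Weinberger \cite{cw}, which Davis \cite{da} applied to products of many spheres. What we add is the stable linearization of the tower, the cobordism in Proposition \ref{p6}, and the chains for groups that are not $p$-groups.

It may seem odd that Theorem \ref{th2} has no condition like Milnor's, even though $G$ may contain dihedral groups of order $2p$. The reason is that the two jobs in the proof are given to different spheres. The first sphere of $B'$ makes the odd order elements act freely, and this leaves the last sphere available to be filled in. With a single sphere, the two jobs are in conflict. This is why we need $k\ge2$.

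The same division of labour explains the limits of the method. The last sphere can be filled in only if the $2$-subgroups already act freely on $B$. So we do not reach the groups whose $2$-rank equals the number of spheres, and we do not settle the problem for $2$-groups of rank three. For groups of odd order, on the other hand, Theorem \ref{th2} leaves no surgery problem in any rank. Beyond rank three, what is missing from this approach is only the existence of the chains, which is a question about characters.

\begin{thebibliography}{99}

\bibitem{adu} A. Adem, J. F. Davis, \"O. \"Unl\"u: {\em Fixity and free group actions on products of spheres}, Comment. Math. Helv. {\bf 79} (2004) 758--778.

\bibitem{as} A. Adem, J. H. Smith: {\em Periodic complexes and group actions}, Ann. of Math. {\bf 154} (2001) 407--435.

\bibitem{bc} D. Benson, J. Carlson: {\em Complexity and multiple complexes}, Math. Z. {\bf 195} (1987) 221--238.

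\bibitem{cw} S. Cappell, S. Weinberger: {\em Homology propagation of group actions}, Comm. Pure Appl. Math. {\bf 40} (1987) 723--744.

\bibitem{cwy} S. Cappell, S. Weinberger, M. Yan: {\em Functoriality of isovariant homotopy classification}, arXiv preprint, 2009.

\bibitem{da} J. F. Davis: {\em Any finite group acts freely and homologically trivially on a product of spheres}, Proc. Amer. Math. Soc. {\bf 144} (2016).

\bibitem{td} T. tom Dieck: Transformation Groups. de Gruyter, 1987.

\bibitem{dr} A. Dress: {\em Induction and structure theorems for orthogonal representations of finite groups}, Ann. of Math. {\bf 102} (1975) 291--325.

\bibitem{go} D. Gorenstein: Finite Groups, second edition. Chelsea, 1980.

\bibitem{hy} I. Hambleton, E. Yal\c c\i n: {\em Group actions on spheres with rank one prime power isotropy}, Math. Res. Lett. {\bf 24} (2017); arXiv:1503.06298.

\bibitem{he} A. Heller: {\em A note on spaces with operators}, Illinois J. Math. {\bf 3} (1959) 98--100.

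\bibitem{hu} B. Huppert: Endliche Gruppen I. Springer, 1967.

\bibitem{ja} M. A. Jackson: {\em Qd$(p)$-free rank two finite groups act freely on a homotopy product of two spheres}, J. Pure Appl. Algebra {\bf 208} (2007); arXiv:math/0503746.

\bibitem{kl} M. Klaus: {\em Constructing free actions of $p$-groups on products of spheres}, Algebr. Geom. Topol. {\bf 11} (2011); arXiv:1011.1274.

\bibitem{mtw} I. Madsen, C. B. Thomas, C. T. C. Wall: {\em The topological spherical space form problem II}, Topology {\bf 15} (1976) 375--382.

\bibitem{mi} J. Milnor: {\em Groups which act on $S^n$ without fixed points}, Amer. J. Math. {\bf 79} (1957) 623--630.

\bibitem{ra} A. Ranicki: Algebraic $L$-theory and Topological Manifolds. Cambridge University Press, 1992.

\bibitem{sw} R. G. Swan: {\em Periodic resolutions for finite groups}, Ann. of Math. {\bf 72} (1960) 267--291.

\bibitem{uy1} \"O. \"Unl\"u, E. Yal\c c\i n: {\em Fusion systems and constructing free actions on products of spheres}, Math. Z. {\bf 270} (2012); arXiv:1006.5797.

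\bibitem{uy2} \"O. \"Unl\"u, E. Yal\c c\i n: {\em Constructing homologically trivial actions on products of spheres}, Indiana Univ. Math. J. {\bf 62} (2013) 927--945.

\bibitem{wa1} C. T. C. Wall: Surgery on Compact Manifolds, second edition. Amer. Math. Soc., 1999.

\bibitem{wa2} C. T. C. Wall: {\em Classification of Hermitian forms VI. Group rings}, Ann. of Math. {\bf 103} (1976) 1--80.

\bibitem{we} M. Weiss: {\em Visible $L$-theory}, Forum Math. {\bf 4} (1992) 465--498.

\end{thebibliography}

\end{document}
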